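\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbf E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IP}{IP}
\DeclareMathOperator{\Tree}{Tree}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\pagestyle{plain}

\title{A counting rule for the\\ intersection cohomology of quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

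\begin{abstract}
We show that the intersection Betti numbers of moduli spaces of semistable representations of an acyclic quiver count labeled binary trees. This holds for every dimension vector and every generic stability. The trees index Lefschetz strings, so they also count the differences of consecutive Betti numbers. They can be recognized in polynomial time, which places both quantities in $\#{\sf P}$. The same trees compute the Laurent coefficients of skew-symmetric quantum cluster monomials and theta functions in any rank.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The semistable representations of an acyclic quiver have a projective moduli space \cite{King}. Examples include Grassmannians, spaces of point configurations, and the toric varieties of flow polytopes. When strictly semistable representations exist, the moduli space is usually singular, and one studies its intersection cohomology.

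Reineke \cite{Reineke} computed the Betti numbers in the coprime case by an alternating sum. For generic stability, Meinhardt--Reineke \cite{MR} expressed the intersection Betti numbers as a plethystic logarithm of such sums. Other formulas come from abelianization \cite{MPS,RSW} and from attractor flow trees \cite{AP,AB}; these also involve signs or fractions. Counting formulas were known in special situations, such as Hilbert schemes of path algebras \cite{ER} and, at the level of Euler characteristics, rank two \cite{BLM}.

We address the problem of finding a count without cancellation in general. Following Pak \cite{Pak}, we ask for membership in $\#{\sf P}$: the objects counted must have polynomial size and be recognizable in polynomial time. The same question arises for the differences of consecutive Betti numbers, which are nonnegative by the hard Lefschetz theorem. For Grassmannians this is the unimodality of Gaussian coefficients, made combinatorial by O'Hara \cite{OHara}. One family of trees answers both questions.

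\subsection{Main result}\label{sec:main}
Let $Q$ be an acyclic quiver with vertices $1,\ldots,n$. For $\gamma,\delta\in\Z^n$ put
\[\chi(\gamma,\delta)=\sum_i\gamma_i\delta_i-\sum_{i\to j}\gamma_i\delta_j,\qquad
\ip\gamma\delta=\chi(\delta,\gamma)-\chi(\gamma,\delta),\qquad |\gamma|=\sum_i\gamma_i .\]
Fix a dimension vector $d\neq0$ and a linear form $\theta:\Z^n\to\Z$ with $\theta(d)=0$. A complex representation of dimension $d$ is \emph{semistable} if $\theta\le0$ on its subrepresentations, and \emph{stable} if $\theta<0$ on the proper nonzero ones. Let $M_d$ be the moduli space of semistable representations. If a stable one exists, then $M_d$ has dimension $D=1-\chi(d,d)$.

Call $\theta$ \emph{generic} if $\ip\gamma\delta=0$ whenever $0\le\gamma,\delta\le d$ and $\theta(\gamma)=\theta(\delta)=0$. For every $d$, divisible or not, this holds outside finitely many hyperplanes in $d^\perp$.

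Our rule uses a table of numbers attached to two vertices. Multiply monomials by $x^\gamma x^\delta=t^{\ip\gamma\delta}x^{\gamma+\delta}$. Put $[k]=t^{1-k}+t^{3-k}+\cdots+t^{k-1}$, and for $r\ge0$ let
\[F(\gamma,r)=\prod_{i=0}^{r}\prod_{j\ge0}\bigl(1+(-1)^r\,t^{2i+2j+1-r}x^\gamma\bigr)^{(-1)^r}.\]
When $\ip\gamma\delta=m>0$, the \emph{two-vertex numbers} $\kappa^m_{r,s}(a,b;\rho)$ are defined by
\begin{equation}\label{eq:two}
F(\delta,s)F(\gamma,r)=F(\gamma,r)\Bigl(\,\prod_{a,b\ge1}\ \prod_{\rho\ge0}F(a\gamma+b\delta,\rho)^{\kappa^m_{r,s}(a,b;\rho)}\Bigr)F(\delta,s),
\end{equation}
where $b/a$ increases from left to right. We show in Section~\ref{sec:two} that they exist, are nonnegative integers, and are computable in polynomial time. For $a=b=1$ they are the Clebsch--Gordan multiplicities given by $\sum_\rho\kappa^m_{r,s}(1,1;\rho)[\rho+1]=[m][r+1][s+1]$.

A \emph{tree} $T$, with its \emph{charge} $\gamma_T$ and \emph{spin} $\rho_T$, is one of the following:
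\begin{itemize}
\item a leaf labeled by a vertex $i$, with $\gamma_T=e_i$ and $\rho_T=0$;
\item an ordered pair of trees $(L,R)$ with $m=\ip{\gamma_L}{\gamma_R}>0$, together with an integer label $(a,b,\rho,c)$ such that $a,b\ge1$, $\rho\ge0$ and $1\le c\le\kappa^m_{\rho_L,\rho_R}(a,b;\rho)$. Here $\gamma_T=a\gamma_L+b\gamma_R$ and $\rho_T=\rho$.
\end{itemize}

Linear forms are passed down a tree of charge $d$ as follows. Order $\Q[\varepsilon]$ so that $\varepsilon$ is a positive infinitesimal. The whole tree receives
\[\theta^\varepsilon(\gamma)=\theta(\gamma)+\sum_{i=1}^n\varepsilon^i\bigl(|d|\gamma_i-d_i|\gamma|\bigr).\]
A subtree $T=(L,R)$ that receives $\phi$ passes to both $L$ and $R$ the form
\begin{equation}\label{eq:flow}
\phi_T=\phi+\tau_T\ip{\gamma_T}{\cdot},\qquad\text{where } \tau_T=\frac{\phi(\gamma_L)}{bm}.
\end{equation}
Thus $\phi_T$ vanishes on $\gamma_L$ and $\gamma_R$. Call $T$ \emph{tied} if its \emph{time} $\tau_T$ is $0$. All other subtrees, including leaves, are \emph{free}.

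Attach a word $w(T)$ to each subtree. If $T$ is free, $w(T)$ is the single letter $T$. If $T=(L,R)$ is tied, $w(T)$ is $w(R)$ followed by the entry $(L,b/a,a,\rho,c)$. On subtrees receiving the same form, define two orders by simultaneous recursion:
\begin{itemize}
\item $T\prec T'$ if $\ip{\gamma_T}{\gamma_{T'}}>0$, or if $\ip{\gamma_T}{\gamma_{T'}}=0$ and $T<T'$.
\item $T<T'$ if $w(T)$ precedes $w(T')$ lexicographically, the end of a word being larger than any entry. A first letter $S$ precedes $S'$ if $\ip{\gamma_S}{\gamma_{S'}}<0$; when this pairing is $0$, write $S,S'$ as strings and use alphabetical order. Later entries are compared lexicographically, with $\prec$ in the first coordinate.
\end{itemize}
A tree is \emph{admissible} if it is free and each of its subtrees $T=(L,R)$ satisfies:
\begin{itemize}
\item[(A1)] $\tau_T\ge0$;
\item[(A2)] $R<L$;
\item[(A3)] if $R=(L',R')$ is tied, then $L'\prec L$.
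\end{itemize}
The last two conditions are automatic when $L$ and $R$ are free.

\begin{theorem}\label{thm:main}
Let $\theta$ be generic. If there is a stable representation of dimension $d$, then for $0\le i\le D$,
\[\dim\IH^i(M_d)-\dim\IH^{i-2}(M_d)=\#\{\text{admissible trees of charge $d$ and spin $D-i$}\}.\]
Hence, for every $i$, $\dim\IH^i(M_d)$ counts the admissible trees $T$ of charge $d$ with $\rho_T-|D-i|\in2\Z_{\ge0}$. If there is no stable representation, there is no admissible tree of charge $d$.
\end{theorem}

For example, let $Q$ have arrows $i\to7$ for $1\le i\le6$, with $d=(1^6,2)$ and $\theta=(1^6,-3)$. Then $M_d$ is the Segre cubic threefold, which has ten nodes. Put $f_S=e_7+\sum_{i\in S}e_i$ for $S\subseteq\{1,\ldots,6\}$. There is one admissible subtree of charge $f_S$ if the form it receives is positive on each $e_i$ with $i\in S$, and none otherwise; its spin is $0$. One checks that an admissible tree of charge $d$ is a pair of subtrees of charges $f_S,f_{S^c}$ with $1\notin S$ and $m=2|S|-6>0$, and that its spin is $m-1$. This gives one tree of spin $3$ and five of spin $1$. The even intersection Betti numbers are therefore $1,6,6,1$.

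\begin{corollary}\label{cor:sharp}
Let $Q$ and $d$ be given in unary and $\theta$ in binary. The Betti numbers and the differences in Theorem~\ref{thm:main} are in $\#{\sf P}$, and are $\#{\sf P}$-hard under Turing reductions.
\end{corollary}

The definition of a tree involves only the skew form. For an arbitrary skew form the trees count Laurent coefficients in quantum cluster algebras (Corollary~\ref{cor:theta}).

We note two limits. The two-vertex numbers are obtained by an algorithm; we give no tableau model for them. Also, their nonnegativity rests on geometry, so the rule is not an elementary proof of positivity.

\subsection{Proof methods and organization of the paper}
We use the wall-crossing formalism of Kontsevich--Soibelman \cite{KS}, recalled in Section~\ref{sec:prelim}. The closest earlier work is that of Gross--Hacking--Keel--Kontsevich \cite{GHKK} and Davison--Mandel \cite{DMa}. They prove positivity of scattering diagrams by reducing to two walls, and we owe that idea to them. Their inductions perturb a whole diagram at once. To obtain a count, we need to describe a single contribution and test it without constructing the others.

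There are three ingredients. The first, in Section~\ref{sec:two}, is the positivity of \eqref{eq:two} for whole Lefschetz strings. It comes from symmetric group actions on the intersection cohomology of toric quiver moduli, through the integrality theorem of Davison--Meinhardt \cite{DMe}. A related Schur positivity statement for star quivers appears in work of Tang \cite{Tang}.

The second, in Section~\ref{sec:collect}, is a version of P.~Hall's collection process \cite[Chapter~11]{Hall}, with \eqref{eq:two} in place of the commutator identity. It handles the points where many walls meet, and it produces (A2) and (A3).

The third, in Section~\ref{sec:flow}, is the attractor flow of \cite{KS,AP,AB}, which produces \eqref{eq:flow} and (A1). We run it over an ordered vector space, where one explicit perturbation stays generic along every branch.

Section~\ref{sec:proof} completes the proofs, and Section~\ref{sec:cluster} treats cluster algebras.

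\section{Preliminaries}\label{sec:prelim}

\subsection{The quantum torus}
Let $\ip\cdot\cdot$ be any integral skew form on $\Z^n$. Let $\A$ be the algebra of formal series in the $x^\gamma$, $\gamma\in\Z_{\ge0}^n$, over $\Q((t))$. Put $\Gamma_d=\{\gamma:0\le\gamma\le d,\ \gamma\ne0\}$, and let $\A_d$ be the quotient of $\A$ in which $x^\gamma=0$ for $\gamma\not\le d$.

Monomials on one ray commute. On the series supported on a ray, define ring endomorphisms $\psi_k$ by $\psi_k(x^\gamma)=x^{k\gamma}$ and $\psi_k(t)=(-1)^{k-1}t^k$. Put
\[\Exp(f)=\exp\sum_{k\ge1}\frac{\psi_k(f)}{k},\qquad \E(\gamma,\Omega)=\Exp\Bigl(\frac{t\,\Omega\,x^\gamma}{1-t^2}\Bigr)\quad\text{for }\Omega\in\Q((t)).\]
Then $\E(\gamma,\Omega+\Omega')=\E(\gamma,\Omega)\E(\gamma,\Omega')$ and $F(\gamma,r)=\E(\gamma,[r+1])$. A series on a ray with constant term $1$ is uniquely a product $\prod_\gamma\E(\gamma,\Omega_\gamma)$; we call $\Omega_\gamma$ its \emph{exponent} at $\gamma$.

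\subsection{Factorization by a weight}
Fix a totally ordered $\Q$-vector space $V$. A \emph{weight} is a linear map $\phi:\Q^n\to V$. Let $g\in\A_d$ have constant term $1$. Solving for one coefficient at a time shows that
\[g=g_+\,g^\phi\,g_-\]
for unique elements with constant term $1$ whose other terms $x^\gamma$ have $\phi(\gamma)>0$, $\phi(\gamma)=0$ and $\phi(\gamma)<0$, respectively. In the same way, for any total order on rays, $g$ is uniquely an ordered product of one series on each ray. These factorizations commute with the quotient maps $\A_d\to\A_\gamma$, and $g^\phi$ depends only on the signs of $\phi$ on $\Gamma_d$.

\begin{lemma}\label{lem:refine}
If $\phi'$ has the same sign as $\phi$ at every $\gamma\in\Gamma_d$ with $\phi(\gamma)\ne0$, then $g^{\phi'}=(g^\phi)^{\phi'}$.
\end{lemma}
\begin{proof}
Factor $g^\phi=h_+h_0h_-$ by $\phi'$. Then $g=(g_+h_+)\,h_0\,(h_-g_-)$ is the factorization of $g$ by $\phi'$.
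\end{proof}

\subsection{Cohomology of quiver moduli}
Number the vertices of the acyclic quiver $Q$ so that $i<j$ for each arrow $i\to j$. By Euler's identity for $F(e_i,0)$,
\begin{equation}\label{eq:total}
A_Q:=\sum_{\gamma\ge0}\frac{t^{\chi(\gamma,\gamma)}x^\gamma}{\prod_i\prod_{j=1}^{\gamma_i}(1-t^{2j})}=F(e_n,0)\cdots F(e_1,0).
\end{equation}
For $\theta(\gamma)=0$, put $\IP_\gamma=\sum_j\dim\IH^j(M_\gamma)\,t^{j-\dim M_\gamma}$ if a stable representation of dimension $\gamma$ exists, and $\IP_\gamma=0$ otherwise.

\begin{theorem}[\cite{Reineke}, {\cite[Theorem~1.1]{MR}}]\label{thm:MR}
If $\theta$ is generic, then in $\A_d$,
\[A_Q^\theta=\prod_{\gamma\in\Gamma_d,\ \theta(\gamma)=0}\E(\gamma,\IP_\gamma).\]
\end{theorem}

Our $t$ is $\mathbb L^{-1/2}$ in \cite{MR}. There the skew form is assumed to vanish on all dimension vectors of the given slope. To arrange this, replace $\theta$ by a nearby real form whose rational kernel is spanned by $\Gamma_d\cap\ker\theta$. This changes no sign on $\Gamma_d$.

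We also need the following finer statement. Suppose the skew form vanishes on the dimension vectors of each slope, and fix one slope. Let $\mathcal H_\gamma$ be the rational cohomology of the stack $\mathfrak M_\gamma$ of semistable representations, with $H^i$ placed in degree $i+\chi(\gamma,\gamma)$. The Hall product $*$ makes $\bigoplus_\gamma\mathcal H_\gamma$ a graded algebra. It respects the perverse filtrations of the maps $\mathfrak M_\gamma\to M_\gamma$. The first step $B_\gamma$ of the filtration is $\IH^*(M_\gamma)$ if a stable representation exists, and $0$ otherwise. Let $u$ be the first Chern class of the determinant of the tautological representation.

\begin{theorem}[{\cite[Theorems~A, C and \S6]{DMe}}]\label{thm:DMe}
In the associated graded algebra, $\alpha*\beta=(-1)^{\chi(\gamma,\delta)}\beta*\alpha$ for $\alpha,\beta$ of dimensions $\gamma,\delta$. If all coordinates of $d$ are at most $1$, then multiplication gives an isomorphism
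\[\bigoplus_{\{\gamma^1,\ldots,\gamma^k\}}B_{\gamma^1}[u]\otimes\cdots\otimes B_{\gamma^k}[u]\ \cong\ \operatorname{gr}\mathcal H_d,\]
where the sum is over unordered decompositions of $d$ into nonzero vectors of the fixed slope.
\end{theorem}

The filtration, the product, the subspaces $B_\gamma$ and the class $u$ are natural under automorphisms of the quiver that preserve slopes.

\section{The two-vertex numbers}\label{sec:two}

\subsection{Positivity}
\begin{proposition}\label{prop:pos}
There are unique nonnegative integers $\kappa^m_{r,s}(a,b;\rho)$ satisfying \eqref{eq:two}. They vanish for $\rho>mab+ar+bs$.
\end{proposition}
\begin{proof}
Let $K_{a,b}$ be the quiver with $a$ sources, $b$ sinks, and $m$ arrows from each source to each sink. Give every vertex dimension $1$, so that the Euler form of the dimension vector with itself is $\chi_{a,b}=a+b-mab$. The slope of a representation is the proportion of its dimension at the sources. The skew form vanishes on vectors of equal slope, so Theorem~\ref{thm:DMe} applies. Write $\mathcal H_{a,b}$ and $B_{a,b}$ for the resulting graded representations of $S_a\times S_b$.

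For such a representation $W$, let $\ch W$ be the Frobenius characteristic of $W\otimes\sgn$, with the grading recorded by $t$. It is a symmetric function in two alphabets $X,Y$. Extend the coefficients of $\A$ by these symmetric functions, with $\psi_k(p_j)=p_{jk}$ on power sums. For $0\le\mu\le\infty$ put
\[H_\mu=1+\sum_{b/a=\mu}\ch(\mathcal H_{a,b})\,x^{a\gamma+b\delta}.\]

\smallskip
\noindent\emph{Step 1: the Harder--Narasimhan stratification.}
The stack of all representations of $K_{a,b}$ has as cohomology a polynomial ring in $a+b$ variables of degree $2$, which $S_a\times S_b$ permutes. After the shift by $\chi_{a,b}$, its characteristic is
\[t^{a+b-mab}\,e_a[X/(1-t^2)]\,e_b[Y/(1-t^2)],\]
where $e_a,e_b$ are elementary symmetric functions. This is the coefficient of $x^{a\gamma+b\delta}$ in $\E(\delta,p_1(Y))\E(\gamma,p_1(X))$.

The Harder--Narasimhan strata correspond to ordered partitions of the vertex set into blocks $\beta^1,\ldots,\beta^k$ of decreasing slopes. Such a stratum has the cohomology of the product of the semistable stacks of its blocks, and has codimension $-\sum_{i<j}\chi(\beta^i,\beta^j)$. The stratification is equivariantly perfect \cite{Kirwan}. The stabilizer of a stratum is a Young subgroup, which fixes the Thom class. Finally,
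\[\chi_{a,b}-2\sum_{i<j}\chi(\beta^i,\beta^j)=\sum_i\chi(\beta^i,\beta^i)+\sum_{i<j}\ip{\beta^i}{\beta^j}.\]
Since $\ch$ turns induction from Young subgroups into multiplication,
\begin{equation}\label{eq:HN}
\E(\delta,p_1(Y))\,\E(\gamma,p_1(X))=\prod_{\mu\text{ increasing}}H_\mu.
\end{equation}

\smallskip
\noindent\emph{Step 2: one slope.}
The group $S_a\times S_b$ permutes the summands in Theorem~\ref{thm:DMe}. Consider the exchange of two blocks, each having $a'$ sources and $b'$ sinks. The commutation rule contributes $(-1)^{ma'b'}$, and $\sgn$ contributes $(-1)^{a'+b'}$. Their product is $(-1)^{\chi_{a',b'}}$. This is the Koszul sign, because these stacks have only even cohomology, so all degrees in $B_{a',b'}[u]$ have the parity of $\chi_{a',b'}$.

Thus the representations $\mathcal H_{a,b}\otimes\sgn$ of one slope form the graded symmetric algebra, for the induction product, on the representations $B_{a,b}[u]\otimes\sgn$. The characteristic of a graded symmetric algebra is given by $\Exp$, with our sign in $\psi_k(t)$. Hence
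\begin{equation}\label{eq:ray}
H_\mu=\prod_{b/a=\mu}\E(a\gamma+b\delta,\Psi_{a,b}),\qquad\Psi_{a,b}=t^{-1}\ch B_{a,b}.
\end{equation}
For $ab=0$, the only nonzero exponents are $\Psi_{1,0}=p_1(X)$ and $\Psi_{0,1}=p_1(Y)$.

If $B_{a,b}\ne0$, it is the intersection cohomology of a projective variety of dimension $1-\chi_{a,b}\le mab$, and the grading in $\Psi_{a,b}$ is centered at the middle degree. This variety has an $S_a\times S_b$-invariant ample class. Applying the hard Lefschetz theorem to each isotypic component gives
\begin{equation}\label{eq:schur}
\Psi_{a,b}\in\sum_{\lambda\vdash a,\ \nu\vdash b,\ 0\le\rho\le mab}\Z_{\ge0}\,[\rho+1]\,s_\lambda(X)s_\nu(Y).
\end{equation}

\smallskip
\noindent\emph{Step 3: specialization.}
Substitute $p_k(X)\mapsto\psi_k([r+1])$ and $p_k(Y)\mapsto\psi_k([s+1])$. This homomorphism commutes with every $\psi_k$, and it sends the left side of \eqref{eq:HN} to $F(\delta,s)F(\gamma,r)$. It sends $s_\lambda(X)$ to $s_\lambda(t^{-r},t^{2-r},\ldots,t^r)$ if $r$ is even, and to $s_{\lambda'}(t^{-r},t^{2-r},\ldots,t^r)$ if $r$ is odd. Both are characters of $SL_2$, and the same holds for $Y$. By \eqref{eq:schur}, $\Psi_{a,b}$ becomes a character of $SL_2$ with weights at most $mab+ar+bs$. Writing it as $\sum_\rho\kappa^m_{r,s}(a,b;\rho)[\rho+1]$ turns \eqref{eq:HN} and \eqref{eq:ray} into \eqref{eq:two}. Uniqueness follows from that of ordered factorizations.
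\end{proof}

\subsection{Computation}
\begin{proposition}\label{prop:time}
The number $\kappa^m_{r,s}(a,b;\rho)$ is computable in time polynomial in $m+r+s+a+b$.
\end{proposition}
\begin{proof}
Treat the pairs $(a',b')\le(a,b)$ in order of increasing sum; we describe the last step. Take the coefficient of $x^{a\gamma+b\delta}$ on the left of \eqref{eq:two}. Subtract its coefficient in the ordered product of the factors on the right with smaller charge, which are already known. The difference is $t(1-t^2)^{-1}\sum_\rho\kappa^m_{r,s}(a,b;\rho)[\rho+1]$. With $N=mab+ar+bs$, we need it only up to $t^{N+1}$.

There are polynomially many powers $F^\kappa$ to multiply, and each is found by repeated squaring. A relevant term is a product of at most $a+b$ monomials $t^jx^\beta$ with $j\ge-N$, and the twist in such a product is at least $-mab$. We may therefore discard, at every stage, all powers of $t$ above $(a+b+2)N+1$.

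Every $F$ has constant term $1$ and nonnegative coefficients. So, by Proposition~\ref{prop:pos}, each integer that occurs is bounded by a coefficient of the left side of \eqref{eq:two} in this range. Such a coefficient counts ways to choose at most $a+b$ monomials from a list of polynomial length. Hence it has polynomially many digits.
\end{proof}

\section{Collection in a plane}\label{sec:collect}

Let $P\subseteq\Q^n$ be a plane on which the skew form is nonzero. The set $P\cap\Gamma_d$ lies in an open half-plane, so the relation $\ip\gamma\delta>0$ totally orders its rays.

Let $\mathsf A$ be a finite totally ordered set of \emph{letters}, each with a charge in $P\cap\Gamma_d$ and a spin. Form trees as in \S\ref{sec:main}, but with letters as leaves. Declare the leaves free and all other trees tied, and compare first letters by the order of $\mathsf A$. Then $<$ and $\prec$ are total orders on these trees. Call a tree \emph{basic} if (A2) and (A3) hold for all its subtrees. Write $F(T)=F(\gamma_T,\rho_T)$.

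\begin{proposition}\label{prop:collect}
In $\A_d$,
\[\prod_{S\in\mathsf A}F(S)=\prod_{T\text{ basic},\ \gamma_T\le d}F(T),\]
where the left side is ordered by $<$ and the right side by $\prec$.
\end{proposition}
\begin{proof}
We maintain the left side as a product over a \emph{collected} list of trees followed by a \emph{waiting} list. At the start, the collected list is empty and the waiting list is $\mathsf A$. We show that the following hold at every stage:
\begin{itemize}
\item[(i)] the waiting list increases for $<$;
\item[(ii)] the collected list increases for $\prec$, and its members precede all waiting trees for $\prec$;
\item[(iii)] each entry after the first in the word of a waiting tree begins with a collected tree.
\end{itemize}

Let $L$ be the $\prec$-smallest waiting tree. Each waiting tree $R$ to its left has $R<L$ and $L\prec R$, so $\ip{\gamma_L}{\gamma_R}>0$. Move $F(L)$ past all these factors by \eqref{eq:two}, and append $L$ to the collected list. Immediately to the left of each such $R$, this \emph{creates} every tree $(L,R)$ of charge at most $d$, once for each possible label. Factors with equal $b/a$ commute, so we may list the new trees in lexicographic order of $(b/a,a,\rho,c)$.

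A new tree $T=(L,R)$ has $\ip{\gamma_L}{\gamma_T}>0$, so (ii) persists. So does (iii). For (i), note that $T<R$, because $w(T)$ extends $w(R)$. Let $T'<R$ be an older waiting tree. Either $w(T')$ is smaller than $w(R)$ at some position of $w(R)$, or it extends $w(R)$. In the second case its next entry begins with a tree $\prec L$, by (ii) and (iii). In both cases $T'<T$. This proves (i).

By (ii) no tree is collected twice, and by Proposition~\ref{prop:pos} there are finitely many trees of charge at most $d$. So the process ends with an empty waiting list.

It remains to see which trees appear. Suppose $L$ and $R$ appear and $\ip{\gamma_L}{\gamma_R}>0$. A tree $(L,R)$ of charge at most $d$ is created exactly when $R$ is waiting to the left of $L$ at the moment $L$ is collected. Since $L\prec R$, the tree $R$ has not yet been collected. It already exists if and only if it is a letter, or $R=(L',R')$ with $L'\prec L$; this is (A3). It then lies to the left of $L$ if and only if (A2) holds. By induction on the number of leaves, the trees that appear are the basic ones.
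\end{proof}

\begin{example}
Take letters $R_1<R_2<L$ of spin $0$ and charges $\delta,\delta,\gamma$, with $\ip\gamma\delta=1$. Here \eqref{eq:two} is the pentagon identity and creates a single factor. Collecting $L$ leaves the waiting list $(L,R_1),\,R_1,\,(L,R_2),\,R_2$. Later $(L,R_2)$ passes $R_1$ and creates $((L,R_2),R_1)$. The tree $((L,R_1),R_2)$ has the same charge but fails (A2).
\end{example}

\section{Flows and the tree formula}\label{sec:flow}

\subsection{Transverse weights}
Fix $g\in\A$ with constant term $1$, and a nonzero $\gamma\ge0$. A weight $\phi$ is \emph{$\gamma$-transverse} if
\[\ker\phi\cap\ker\ip\gamma\cdot=\Q\gamma.\]
Then $\phi_\tau=\phi+\tau\ip\gamma\cdot$ is $\gamma$-transverse for every $\tau\in V$.

Work in $\A_\gamma$. Call $\tau$ \emph{critical} if $\phi_\tau(\delta)=0$ for some $\delta\in\Gamma_\gamma\setminus\Q\gamma$. By transversality each $\delta$ gives at most one critical value, and the signs of $\phi_\tau$ on $\Gamma_\gamma$ change only at these values. For $\tau$ not critical, $g^{\phi_\tau}$ is supported on the ray of $\gamma$. Let $\Omega^+_\phi(\gamma)$ and $\Omega^-_\phi(\gamma)$ be its exponent at $\gamma$ for small positive and small negative $\tau$, respectively.

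\begin{definition}
Put $\iota(\gamma)=1$ if $\gamma$ is some $e_i$, and $\iota(\gamma)=0$ otherwise. The series $g$ is \emph{elementary} if, for all $\gamma$ and all $\gamma$-transverse $\phi$, we have $\Omega^+_{\phi_\tau}(\gamma)=\iota(\gamma)$ for large $\tau$.
\end{definition}

If $g$ is elementary, then adding up the jumps along the flow gives
\begin{equation}\label{eq:jumps}
\Omega^+_\phi(\gamma)=\iota(\gamma)+\sum_{\tau>0\text{ critical}}\bigl(\Omega^-_{\phi_\tau}(\gamma)-\Omega^+_{\phi_\tau}(\gamma)\bigr).
\end{equation}

\begin{lemma}\label{lem:joint}
Let $\tau$ be critical and $\sigma=\phi_\tau$. Then $P=\ker\sigma$ is a plane on which the skew form is nonzero, and $\sigma$ is $\delta$-transverse for each $\delta\in P\cap\Gamma_\gamma$. Moreover,
\begin{equation}\label{eq:joint}
\prod_{\delta\in P\cap\Gamma_\gamma}\E(\delta,\Omega^+_\sigma(\delta))=g^\sigma=\prod_{\delta\in P\cap\Gamma_\gamma}\E(\delta,\Omega^-_\sigma(\delta)).
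\end{equation}
Here, whenever $\delta$ stands to the left of $\delta'$, we have $\ip\delta{\delta'}\le0$ in the first product and $\ip\delta{\delta'}\ge0$ in the second.
\end{lemma}
\begin{proof}
The space $P$ is larger than $\Q\gamma$ and meets $\ker\ip\gamma\cdot$ in $\Q\gamma$. So it is a plane and the form on it is nondegenerate. Thus $P\cap\ker\ip\delta\cdot=\Q\delta$ for $0\neq\delta\in P$.

Factor $g^\sigma$ into rays in the first order, and let $\sigma'=\sigma+\eta\ip\delta\cdot$ with $\eta>0$ small. Then $\sigma'$ is positive on the rays to the left of $\delta$ and negative on those to its right. So the factor on the ray of $\delta$ is $(g^\sigma)^{\sigma'}$, which is $g^{\sigma'}$ by Lemma~\ref{lem:refine}. Its exponent at $\delta$ is $\Omega^+_\sigma(\delta)$. For the second order, use $-\eta$.
\end{proof}

\subsection{The tree formula}
For $\gamma$-transverse $\phi$, let $\Tree(\gamma,\phi)$ be the set of trees of charge $\gamma$ that are admissible when the whole tree receives $\phi$.

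\begin{theorem}\label{thm:tree}
If $g$ is elementary and $\phi$ is $\gamma$-transverse, then
\[\Omega^+_\phi(\gamma)=\sum_{T\in\Tree(\gamma,\phi)}[\rho_T+1].\]
\end{theorem}
\begin{proof}
We induct on $|\gamma|$ and match the terms of \eqref{eq:jumps}. Trees with one leaf account for $\iota(\gamma)$. Any other $T=(L,R)\in\Tree(\gamma,\phi)$ has $\tau_T>0$. This value is critical, since $\phi_T(\gamma_L)=0$ and $\gamma_L\notin\Q\gamma$.

Fix a critical $\tau>0$, with $\sigma$ and $P$ as in Lemma~\ref{lem:joint}. Take as letters the trees in
\[\mathsf A=\bigsqcup_{\delta\in P\cap\Gamma_\gamma,\ \delta\ne\gamma}\Tree(\delta,\sigma),\]
ordered as first letters are in \S\ref{sec:main}. The monomial $x^\gamma$ is central in $\A_\gamma$. So by induction, the first product in \eqref{eq:joint} equals
\[\E(\gamma,\Omega^+_\sigma(\gamma))\prod_{S\in\mathsf A}F(S).\]
Proposition~\ref{prop:collect} rewrites this in the order of the second product. Comparing exponents at $\gamma$ gives
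\[\Omega^-_\sigma(\gamma)-\Omega^+_\sigma(\gamma)=\sum_T[\rho_T+1],\]
summed over the basic trees of charge $\gamma$ on the letters $\mathsf A$.

It remains to identify these with the members of $\Tree(\gamma,\phi)$ of time $\tau$. Given a basic tree, replace each letter by the tree that it names. All charges in the basic tree lie in $P$. Hence the whole tree has time $\tau$ and passes on $\sigma$, and each proper subtree that is not a letter has time $0$ and passes on $\sigma$. Each letter therefore receives $\sigma$, so it is free and admissible. The two meanings of ``tied'' agree, and so do the two definitions of the orders. The resulting tree is admissible.

Conversely, take $T\in\Tree(\gamma,\phi)$ with $\tau_T=\tau$, and cut it at its maximal free proper subtrees. These receive $\sigma$, have charges in $P\cap\Gamma_\gamma$ different from $\gamma$, and are admissible. So they are letters, and by (A2) and (A3) what remains is a basic tree. The two constructions are inverse to each other and preserve spin.
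\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:sharp}}\label{sec:proof}

\begin{lemma}\label{lem:acyclic}
The series $A_Q$ is elementary.
\end{lemma}
\begin{proof}
In $\A_\gamma$, only the factors of \eqref{eq:total} in the support of $\gamma$ survive. Suppose this support contains an arrow. Then it contains a vertex $i$ that has, within the support, an incoming arrow and no outgoing one. The factor $F(e_i,0)$ commutes with those on its left, so $A_Q=F(e_i,0)A'$, where $A'$ does not involve the vertex $i$. Since $\ip\gamma{e_i}>0$, we have $\phi_\tau(e_i)>0$ for large $\tau$. Then $A_Q^{\phi_\tau}=(A')^{\phi_\tau}$, whose exponent at $\gamma$ is $0=\iota(\gamma)$.

If the support contains no arrow, all factors commute. For noncritical $\tau$, the series $A_Q^{\phi_\tau}$ is then $F(e_i,0)$ if $\gamma$ is a multiple of some $e_i$, and $1$ otherwise. Its exponent at $\gamma$ is again $\iota(\gamma)$.
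\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $V=\Q[\varepsilon]$ and $g=A_Q$. The kernel of $\theta^\varepsilon$ is $\Q d$, so $\theta^\varepsilon$ is $d$-transverse and $0$ is not critical. By Lemma~\ref{lem:refine}, $g^{\theta^\varepsilon}=(g^\theta)^{\theta^\varepsilon}$ in $\A_d$. The factors in Theorem~\ref{thm:MR} commute because $\theta$ is generic, so this series is the product of those on the ray of $d$. Now Lemma~\ref{lem:acyclic} and Theorem~\ref{thm:tree} give
\[\IP_d=\Omega^+_{\theta^\varepsilon}(d)=\sum_{T\in\Tree(d,\theta^\varepsilon)}[\rho_T+1].\]
All three assertions follow by comparing coefficients.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Let $\beta=\max_{i,j}|\ip{e_i}{e_j}|$. A tree of charge $d$ has at most $|d|$ leaves, and each of its subtrees has $a,b\le|d|$ and $m\le\beta|\gamma_L||\gamma_R|$. By Proposition~\ref{prop:pos} and induction, $\rho_T\le\beta|\gamma_T|^2$. So Proposition~\ref{prop:time} checks every label in polynomial time, and the labels $c$ have polynomially many digits.

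A form is stored as $n$ polynomials in $\varepsilon$ of degree at most $n$, over a common denominator. Each use of \eqref{eq:flow} multiplies that denominator by $bm$ and adds polynomially many digits to the numerators. A branch has at most $|d|$ such steps, so all times are computed in polynomial time. To compare two subtrees, find the first position where their words differ. At most one recursive comparison is then needed, and it involves smaller trees. Thus admissibility is decidable in polynomial time, which proves membership in $\#{\sf P}$.

For hardness, take $\ell$ sources, each with one arrow to a common sink, and $d=(1^\ell,2)$. Let $\theta=(2w_1,\ldots,2w_\ell,-W)$, where the $w_i$ are positive integers with odd sum $W$. This $\theta$ is generic. Call $S\subseteq\{1,\ldots,\ell\}$ \emph{short} if $\sum_{i\in S}w_i<W/2$. The space $M_d$ is smooth, and by Klyachko \cite{Klyachko},
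\[q(q-1)\sum_j\dim H^{2j}(M_d)\,q^j=(1+q)^{\ell-1}-\sum_{S\text{ short}}q^{|S|}.\]
So the Betti numbers, or their differences, determine the number of short sets of each size.

Now take positive integers $a_1,\ldots,a_k$ with sum $A$, and an integer $0\le C\le A$. Use as weights the $a_i$, then $k+2$ copies of $A+1$, and finally $(k+2)(A+1)+A-2C-1$. Every set of size at most $k+1$ that avoids the last weight is short. A set containing the last weight is short exactly when its other members are among the $a_i$ and have sum at most $C$. So we can count the solutions of a knapsack inequality, which is $\#{\sf P}$-hard.
\end{proof}

\section{Application to quantum cluster algebras}\label{sec:cluster}

Davison \cite{Davison} proved that the Laurent coefficients of skew-symmetric quantum cluster monomials are sums of quantum integers. Davison--Mandel \cite{DMa} proved positivity for all quantum theta functions, and asked for the same stronger property \cite[Conjecture~1.4]{DMa}. Expansion formulas for cluster variables were known in rank two \cite{Rupel} and for surfaces \cite{Huang}. We count the quantum integers that occur, in any rank.

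A quantum seed as in \cite{DMa} gives a lattice $\mathsf L$ with a skew form $\omega$, and linearly independent exchange vectors $v_1,\ldots,v_n$ with $\omega(v_i,\mathsf L)\subseteq\Z$. For each $v_0\in\mathsf L$ there is a theta function, and every quantum cluster monomial is one of these \cite[Theorem~1.1]{DMa}. In the initial cluster it has an expansion
\[\vartheta_{v_0}=\sum_{\gamma\ge0}c_\gamma(t)\,z^{v_0+\sum_i\gamma_iv_i}.\]
Put $\ip{e_i}{e_j}=\omega(v_i,v_j)$ for $0\le i,j\le n$.

We recall the construction, recording a point $v\in\mathsf L_\R$ by the form $\zeta$ on $\Q^n$ with $\zeta(e_i)=\omega(v,v_i)$. A wall in $\delta^\perp$ is \emph{incoming} if it contains $\ip\delta\cdot$. Each skew form has a consistent scattering diagram, unique up to equivalence, whose incoming walls are the hyperplanes $e_i^\perp$ with functions $F(e_i,0)$. Consistency provides a series $g$ such that the function at a general point $\zeta$ of a wall is $g^\zeta$; see \cite{KS}, \cite[\S1]{GHKK} and \cite{DMa}.

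The coefficient $c_\gamma(t)$ is a sum over \emph{broken lines}, which start with the monomial $z^{v_0}$. While a line carries the exponent $v_0+\sum\gamma_iv_i$, it moves in the direction $-\ip{e_0+\gamma}{\cdot}$. At a wall with function $h$, its monomial is replaced by a term of its conjugate by $h^{\pm1}$. The sign depends on the direction of crossing, and is the one for which the initial walls produce polynomials. The lines end at a general point of the initial chamber. This is the orthant where all $\zeta(e_i)$ have one sign, fixed by the convention for the seed.

Let $\phi(e_i)=\pm\varepsilon^i$ for $1\le i\le n$, with that sign, and define $\phi(e_0)$ by $\phi(e_0+\gamma)=0$.

\begin{corollary}\label{cor:theta}
We have
\[c_\gamma(t)=\sum_{T\in\Tree(e_0+\gamma,\phi)}[\rho_T+1].\]
If $\gamma$ and the integers $\omega(v_i,v_j)$ are given in unary, then the coefficients of $c_\gamma(t)$, and the multiplicities of the quantum integers in it, are in $\#{\sf P}$.
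\end{corollary}
\begin{proof}
Take $V=\R$ and let $\varepsilon$ be a small positive transcendental number. There are finitely many trees of charge $e_0+\gamma$, so this does not change which are admissible. The kernel of $\phi$ is $\Q(e_0+\gamma)$.

Let $g$ be the series of the diagram for the form on $\Z^{n+1}$. It is elementary: modulo high degree there are finitely many walls, each a closed cone, so a ray in the direction $\ip\delta\cdot$ eventually lies on no wall of $\delta^\perp$ except the incoming ones. By uniqueness, setting $x^{e_0}=0$ recovers the diagram of the seed. By Theorem~\ref{thm:tree}, it suffices to prove that $c_\gamma(t)=\Omega^+_\phi(e_0+\gamma)$.

The flow $\phi_\tau$, restricted to $\Q^n$, runs backwards along the last segment of a broken line. At a critical value, the plane $P$ of Lemma~\ref{lem:joint} is spanned by $e_0+\gamma$ and some $\delta\in\Gamma_\gamma$, and the ray of $\delta$ is extreme in $P\cap\Gamma_{e_0+\gamma}$. Setting $x^{e_0}=0$ in \eqref{eq:joint} shows that the factor $h$ on this ray is the same in both products, and is the wall function of the seed. The remaining factors multiply to $1+t(1-t^2)^{-1}Y^\pm$, where
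\[Y^\pm=\sum_{e_0+\gamma'\in P,\ 0\le\gamma'\le\gamma}\Omega^\pm_\sigma(e_0+\gamma')\,x^{e_0+\gamma'}.\]
So \eqref{eq:joint} says that $Y^-=hY^+h^{-1}$ if $\ip{e_0+\gamma}\delta>0$, and $Y^-=h^{-1}Y^+h$ otherwise. This is the bending rule.

Thus \eqref{eq:jumps} is the recursion that sorts broken lines by their last bend, with $\iota$ accounting for the line that never bends. The equality follows by induction on $|\gamma|$, for all endpoints at once. The verification of trees in the proof of Corollary~\ref{cor:sharp} used only the skew form, so it applies here as well.
\end{proof}

\end{document}
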